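\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,times}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\begin{document}

\title[Chern Classes and Large Fundamental Groups]{Chern Classes and Large Fundamental Groups in Arbitrary Characteristic}
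\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the inequality $c_1^2\geq c_2$ for projective varieties of any dimension whose topological or \'etale fundamental group is large. The only obstructions are self-correspondences that fix a divisor and act trivially on the fundamental group and, in positive characteristic, the failure of generic semipositivity. For surfaces we allow arbitrary normal singularities. In particular, $K^2\geq6\chi$ holds for minimal surfaces of general type that map birationally into an abelian variety in any characteristic, or into a non-positively curved quasi-projective manifold. Finally, aspherical projective threefolds satisfy $K^3\geq24\chi(\omega)$.
\end{abstract}

\maketitle

\section*{Introduction}

Surfaces of general type with small $K^2/\chi$ tend to have small fundamental groups. For example, Liedtke \cite{lie} extended the inequalities of Beauville and Castelnuovo to positive characteristic, and he showed that surfaces on the Noether lines are algebraically simply connected. Conversely, one would like to know which inequality a large fundamental group forces.

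This question has mostly been studied for a minimal surface of general type with a generically finite morphism $\alpha$ to an abelian variety. Here, one has
\begin{center}
\begin{tabular}{lll}
\emph{Severi's inequality} & $K^2\geq4\chi$ & for every such $\alpha$,\\[1mm]
\emph{Reid's inequality} & $K^2\geq6\chi$ & if $\alpha$ is birational onto its image.
\end{tabular}
\end{center}
The first is due to Pardini \cite{par} over the complex numbers and to Yuan and Zhang \cite{yz} in positive characteristic. The second was conjectured by Reid \cite{reid}. Barja, Pardini and Stoppino \cite{bps} obtained $K^2\geq5\chi$ under this hypothesis, and the conjecture is proved in the recent preprint \cite{sev}. We know of no earlier proof in positive characteristic.

By Noether's formula, Reid's inequality says $c_1^2\geq c_2$. We show that it requires no abelian variety, only a covering that is \emph{large} in the sense of Koll\'ar \cite{kol}: it must be non-trivial over every curve. The covering may be pro-\'etale or, over $\CC$, topological. Its group is arbitrary, and need be neither linear nor residually finite.

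Branched covers of abelian surfaces can violate the inequality, so a substitute for birationality is needed. We call a variety \emph{primitive} if it has no finite self-correspondence, other than the identity, that fixes a divisor pointwise and acts trivially on the covering. See Definition \ref{def:primitive} for the precise formulation.

\begin{Theoremx}
Let $S$ be a normal projective surface with a large covering, in any characteristic $p\geq0$. Let $X$ be its minimal resolution. Then
$$K_X^2\,\geq\,6\chi(\OO_X),$$
unless $S$ is not primitive, or $p>0$ and $X$ carries a $p$-closed foliation of positive degree.
\end{Theoremx}

The constant is optimal, and each exception occurs without the other. The second one is realized by the generic $\alpha_{\mathcal L}$-torsors of \cite{lie}. The method also works in higher dimension.

\begin{Theoremx}
Let $X$ be a smooth projective $n$-fold, $n\geq2$, that is primitive for a large covering. In characteristic zero,
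$$(c_1^2-c_2)\cdot H_1\cdots H_{n-2}\,\geq\,0$$
for all nef divisors $H_i$. In positive characteristic this holds for very ample $H_i$, provided that $\Omega_X$ is nef on some smooth complete intersection curve $H_1\cap\dots\cap H_{n-1}$.
\end{Theoremx}

The same inequality is well known if $\Omega_X$ is nef \cite{dps}. However, large coverings need not even be Stein \cite{oai}, and our proof uses no holomorphic functions or $1$-forms on them. Primitivity can be checked in several natural situations.

\begin{Theoremx}
A minimal surface of general type satisfies $K^2\geq6\chi$ if it has a morphism, birational onto its image, to
\begin{enumerate}
\item an abelian variety in arbitrary characteristic, or
\item a complex quasi-projective manifold with a complete K\"ahler metric of non-positive sectional curvature.
\end{enumerate}
\end{Theoremx}

\begin{Theoremx}
Every aspherical smooth complex projective threefold satisfies
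$$K_X^3\,\geq\,24\,\chi(\omega_X).$$
\end{Theoremx}

The last inequality would also follow if aspherical projective manifolds had nef cotangent bundles, as conjectured by Liu, Maxim and Wang; see \cite{dcp} for a discussion.

The idea is to unwrap $X\times X$ around its diagonal. On the resulting covering, one fixed line bundle has sections that vanish to any prescribed order along the diagonal, and their base scheme is finite over $X$. Primitivity allows us to split off the part supported on the diagonal. This gives a vanishing theorem for sheaves of principal parts, and the leading term of their Euler characteristic is $c_1^2-c_2$.

Several ingredients have a history. Koll\'ar \cite{kol} used large coverings to produce sections with high multiplicity at a point. Napier and Ramachandran \cite{nr} played an infinite-dimensional space of $L^2$-sections against finitely many conditions along a compact subvariety. Pardini \cite{par} removed error terms by passing to coverings.

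Let us also say what is not proved. We do not show that a non-primitive variety is an actual branched cover. We do not treat surfaces on which the curves with finite monodromy cannot be contracted, nor singular varieties of dimension at least three. Nothing is claimed for finite fundamental groups.

\medskip

In Section \ref{sec:diagonal} we construct the base scheme, and in Section \ref{sec:inequality} we prove the first two theorems. Section \ref{sec:applications} contains the applications, and Section \ref{sec:examples} the examples. Appendix \ref{sec:appendix} gives a local inequality for minimal resolutions, which we prove by lifting to characteristic zero and deforming to a Stein surface.

\section{Large coverings and the diagonal}
\label{sec:diagonal}

Let $S$ be a normal projective variety of dimension $n\geq2$ over an algebraically closed field $k$ of characteristic $p\geq0$. A \emph{covering} of $S$ is a connected $G$-torsor $\wt S\to S$ of one of two kinds.
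\begin{itemize}
\item[-] In the \emph{\'etale case}, $G$ is profinite and $\wt S$ is a limit of finite \'etale Galois covers.
\item[-] In the \emph{topological case}, $k=\CC$, the group $G$ is discrete and $\wt S$ is a covering space.
\end{itemize}

\begin{Definition}
The covering is \emph{large} if its pull-back along every non-constant morphism $C\to S$ from a smooth connected projective curve is a non-trivial torsor.
\end{Definition}

Equivalently, the image of $\pi_1(C)$ in $G$ is always infinite. In particular, $S$ contains no rational curves.

\begin{Definition}
\label{def:primitive}
A \emph{$G$-trivial correspondence} consists of
\begin{enumerate}
\item a normal projective variety $\Gamma$ and two different finite surjective morphisms $f,g:\Gamma\to S$,
\item a prime divisor $F\subset\Gamma$ with $f|_F=g|_F$, and
\item an isomorphism of $G$-torsors $f^*\wt S\cong g^*\wt S$ that is the identity over $F$.
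\end{enumerate}
We call $S$ \emph{primitive} if it has no $G$-trivial correspondence.
\end{Definition}

From now on, $\pi:X\to S$ is the identity of a smooth variety or the minimal resolution of a surface. We set $\wt X=\pi^*\wt S$ and $W=X\times X$, and we consider
$$\Pi\,:\,Y=(\wt X\times\wt X)/G\ \longrightarrow\ \ov Y=(\wt S\times\wt S)/G .$$
This is the base change of $\pi\times\pi$ along the covering $\ov Y\to S\times S$. A lift to $Y$ of a morphism $(f,g):Z\to W$ is the same as an isomorphism $f^*\wt X\cong g^*\wt X$. Thus, the identity lifts the diagonal to $\Delta\subset Y$, and similarly we obtain $\ov\Delta\subset\ov Y$. The ideal of $\Delta$ is denoted by $I$.

In the \'etale case, $Y$ is the limit of the finite \'etale covers $Y_i\to W$ that belong to the finite quotients of $G$. We use the same notation on each $Y_i$.

\begin{Proposition}
\label{prop:base}
There is an ample line bundle $A$ on $X$ such that $N=A\boxtimes A$ has the following property. For every $a\geq1$ there is a coherent ideal $\bb\subseteq I^a$, on $Y$ in the topological case and on some $Y_i$ in the \'etale case, such that
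\begin{enumerate}
\item $\bb\otimes N$ is generated by global sections,
\item the subspace $B$ defined by $\bb$ is finite over $W$, and
\item there is an isomorphism between the two pull-backs of $\wt X$ to $B$ that is the identity over $\Delta$.
\end{enumerate}
\end{Proposition}

The point is that $A$ does not depend on $a$.

\begin{proof}
We start with the topological case. Fix a K\"ahler metric on $W$, take $A$ sufficiently positive, and pull back all metrics to $Y$. Let $V$ be the Hilbert space of holomorphic $L^2$-sections of $N$ on $Y$.

There is a constant $C$ such that for each $y\in Y$ some $s\in V$ satisfies $|s(y)|=1$ and $\|s\|\leq C$. This is the usual application of H\"ormander's estimate on a complete K\"ahler manifold, with a weight that has a logarithmic pole at $y$ and is supported in a ball of fixed radius. The required positivity of $A$ and the constant $C$ are uniform because $W$ is compact. Moreover, by the mean value inequality, every element of $V$ tends to zero at infinity.

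The kernel $K$ of $V\to H^0(N/I^aN)$ is closed and of finite codimension. Let $\bb$ be its base ideal, and let $s_1,\dots,s_r$ be an orthonormal basis of $K^\perp$. Every base point $y$ of $K$ satisfies $\sum|s_i(y)|^2\geq C^{-2}$. Hence $B$ is compact, which gives (2). Properties (1) and (3) hold by construction.

In the \'etale case, let $H_0$ be very ample on $X$ such that $A=\omega_X\otimes H_0^{2n+1}$ is ample. Let $q_i:Y_i\to W$ be the projection. We claim that $q_{i*}q_i^*N$ is globally generated. If $p=0$, it is $0$-regular with respect to $H=H_0\boxtimes H_0$ by Kodaira vanishing. If $p>0$, we use the trace of Frobenius as in \cite{kee}. It exhibits our sheaf as a quotient of $q_{i*}F^e_*\omega_{Y_i}\otimes H^{2n+1}$, which is $0$-regular for $e\gg0$ by Serre vanishing. This proves the claim.

Let $K_i\subseteq V_i=H^0(Y_i,N)$ be the kernel of the map to $H^0(N/I^aN)$, and let $B_i\subseteq Y_i$ be its base scheme. The target is finite-dimensional and independent of $i$. Hence there is an $i$ such that $V_j=V_i+K_j$ for all $j\geq i$. By the claim, $V_i$ then generates $\OO_{B_j}\otimes N$ as an $\OO_W$-module, and so $B_j\to B_i$ is a closed immersion. These closed subschemes stabilize. After increasing $i$, we thus have $B_j\cong B_i$ for all $j\geq i$. Then $B=B_i$ lifts to $Y$ compatibly with $\Delta$, which gives (3).
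\end{proof}

In the \'etale case we henceforth write $Y$ and $\ov Y$ for the finite level just chosen. In the topological case, $B$ and its infinitesimal neighborhoods are projective schemes by GAGA. We put $\ov B=\Pi(B)$.

\begin{Lemma}
\label{lem:finite}
If the covering is large, then both projections $\ov B\to S$ are finite. If moreover $S$ is primitive, then every $n$-dimensional component of $\ov B$ other than $\ov\Delta$ meets $\ov\Delta$ in dimension at most $n-2$.
\end{Lemma}

\begin{proof}
Suppose that one projection contracts a curve in $\ov B$. The other one does not, because $\ov B$ is finite over $S\times S$. Choose a smooth curve $C\to B$ that dominates this curve. By Proposition \ref{prop:base}(3), both pull-backs of $\wt S$ to $C$ are trivial, contradicting largeness.

Next, suppose that an $n$-dimensional component other than $\ov\Delta$ meets $\ov\Delta$ in dimension $n-1$. Let $\Gamma$ be its normalization, $f,g$ the projections, and $F\subset\Gamma$ a prime divisor lying over $\ov\Delta$. Since $\ov\Delta$ is open and closed in the preimage of the diagonal of $S\times S$, we have $f\neq g$. The map $\Pi$ is an isomorphism over the generic point of $F$. Hence Proposition \ref{prop:base}(3) gives an isomorphism $f^*\wt S\cong g^*\wt S$ on an open set that meets $F$, and it is the identity over $F$. It extends to $\Gamma$ by normality. This is a $G$-trivial correspondence.
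\end{proof}

\section{The inequality}
\label{sec:inequality}

We first prove the inequality under a semipositivity condition, and afterwards discuss when this condition holds.

Let $H_1,\dots,H_{n-2}$ be very ample and let $H$ be ample on $S$. For a general complete intersection $T=H_1\cap\dots\cap H_{n-2}$ we consider the smooth surface $\Sigma=\pi^{-1}(T)$. If $n=2$, then $T=S$ and $\Sigma=X$. The condition is
\begin{equation}
\label{semipos}
\operatorname{Hom}(\Sym^i\Omega_X|_\Sigma,\,M)=0
\quad\text{for all }i\geq0\text{ and }M\in\operatorname{Pic}\Sigma\text{ with }M\cdot H<0.
\end{equation}

\begin{Proposition}
\label{prop:main}
Let $S$ be primitive for a large covering. Suppose that \eqref{semipos} holds for a Zariski dense set of complete intersections $T$, possibly after extending $k$. Then
$$(c_1(X)^2-c_2(X))\cdot\Sigma\,\geq\,0.$$
\end{Proposition}

\begin{proof}
Fix $a\geq1$ and choose $\bb$ as in Proposition \ref{prop:base}. The conclusions of Lemma \ref{lem:finite} persist when $k$ is extended. We choose a general $T$ satisfying \eqref{semipos} and restrict everything to $T$ in the second factor, keeping the notation.

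Now $Y$ is smooth of dimension $n+2$, and $\Delta\cong\Sigma$ has conormal bundle $\Omega_X|_\Sigma$. By Lemma \ref{lem:finite} and the generality of $T$, the space $\ov B$ has dimension two, and its two-dimensional components other than $\ov\Delta\cong T$ meet $\ov\Delta$ in finite sets. For $j\gg0$ we put
$$d=aj,\qquad L=N^{2j},\qquad \cF_i=\Pi_*(I^iL).$$

\emph{Step 1: the sheaf $\cM=\Pi_*(L/\bb^jL)$ is a quotient of $\cF_0$, and $H^1(\cM)=0$.}

Finitely many sections generate $\bb\otimes N$ along $B$. Therefore,
$$\bigoplus_{i\geq0}\,(\bb^i/\bb^{i+1})\otimes N^i$$
is a quotient of a polynomial algebra $\OO_B[t_1,\dots,t_r]$, and so it defines a coherent sheaf on $B\times\mathbb A^r$. Since $N$ is ample on $B$, Serre vanishing over $\mathbb A^r$ gives an $l_0$ such that
$$H^1\bigl(B,\,(\bb^i/\bb^{i+1})\otimes N^{i+l}\bigr)=0\qquad\text{for all }i\geq0,\ l\geq l_0 .$$
Thus, $H^1(L/\bb^jL)=0$ for $j\geq l_0$. The Leray spectral sequence gives $H^1(\cM)=0$.

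Let $\mu$ be the blow-up of $\bb$, with exceptional Cartier divisor $E$. The line bundle $\mu^*N(-E)$ is globally generated and $\mu$-ample, and $N$ is $\Pi$-ample. Hence $\mu^*N^2(-E)$ is ample over $\ov Y$. Over a neighborhood of the compact set $\ov B$ and for $j\gg0$, we have $R\mu_*\OO(-jE)=\bb^j$, and relative Serre vanishing gives $R^1\Pi_*(\bb^jL)=0$. So $\cF_0\to\cM$ is surjective.

\smallskip
\emph{Step 2: splitting off the diagonal.}

Let $\cM_0$ be the quotient of $\cM$ by the subsheaf of sections that vanish at the generic point of $\ov\Delta$. Let $\cM_1$ be the quotient by the sections that vanish at the generic points of all other two-dimensional components of $\ov B$. The kernel of
$$\cM\,\to\,\cM_0\oplus\cM_1$$
has support of dimension at most one, and so its $H^2$ vanishes. The cokernel is supported on the intersection of the supports of $\cM_0$ and $\cM_1$. This set is finite, and so $H^1$ of the cokernel vanishes. Step 1 now gives $H^1(\cM_0)=0$.

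\smallskip
\emph{Step 3: we have $H^1(\cF_0/\cF_d)=0$.}

Since $\bb^j\subseteq I^d$, the sheaf $\cF_0/\cF_d$ is a quotient of $\cM$. It embeds into $\Pi_*(L/I^dL)$, and $L/I^dL$ is locally free over $\OO_\Sigma$. Hence no non-zero section of $\cF_0/\cF_d$ vanishes at the generic point of $\ov\Delta$, and we obtain a surjection $\cM_0\to\cF_0/\cF_d$.

For $l\gg d$ the map $\cF_l\to\cM_0$ is zero at the generic point of $\ov\Delta$, and thus zero. So the kernel of our surjection is a quotient of $\cF_d/\cF_l$. All supports have dimension at most two. By Step 2 it therefore suffices to show that $H^2(\cF_i/\cF_{i+1})=0$ for all $i$.

Now, $\cF_i/\cF_{i+1}$ is a torsion-free sheaf on $T$ that coincides with $\Sym^i\Omega_X\otimes A^{4j}$ on the smooth locus of $T$. If its $H^2$ were non-zero, Serre duality would give a non-zero map to $\omega_T$. This map would extend to a non-zero map
$$\Sym^i\Omega_X|_\Sigma\,\to\,\omega_\Sigma(Z)\otimes A^{-4j}$$
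for some $\pi$-exceptional divisor $Z$. Since $Z\cdot H=0$, the right hand side has negative degree for $j\gg0$, independently of $i$. This contradicts \eqref{semipos}.

\smallskip
\emph{Step 4: Riemann--Roch.}

Step 3 implies $\chi(\cF_0/\cF_d)\geq0$. If $\pi$ is the identity, this says $\chi(L/I^dL)\geq0$. Otherwise, $R^q\Pi_*L=0$ for $q>0$ and $j\gg0$, and the long exact sequence of direct images gives
$$\chi(L/I^dL)\,=\,\chi(\cF_0/\cF_d)+\len R^1\Pi_*(I^dL)-\len R^2\Pi_*(I^dL).$$
The two lengths can be computed on $S\times S$, over which $\ov Y$ is \'etale. By Proposition \ref{prop:local} we again find $\chi(L/I^dL)\geq0$.

Let $\xi$ be the tautological class on the $(n+1)$-fold $\PP(\Omega_X|_\Sigma)$ of rank one quotients. Then
\begin{align*}
\chi(L/I^dL)&=\sum_{i=0}^{d-1}\chi\bigl(\Sigma,\,\Sym^i\Omega_X\otimes A^{4j}\bigr)\\
&=\frac{d^{\,n+2}}{(n+1)!}\int_0^1\Bigl(t\xi+\frac4aA\Bigr)^{n+1}dt\,+\,O(j^{n+1}).
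\end{align*}
Letting $j\to\infty$, we see that the integral is non-negative. Neither $A$ nor the numerical class of $\Sigma$ depends on $a$, and so we may let $a\to\infty$. We conclude
$0\leq\xi^{n+1}=(c_1^2-c_2)\cdot\Sigma$.
\end{proof}

\subsection*{First case: surfaces}

Here, the failure of \eqref{semipos} has a geometric meaning.

\begin{Theorem}
\label{thm:surface}
Let $S$ be a normal projective surface that is primitive for a large covering. Let $X$ be its minimal resolution and $H$ an ample divisor on $S$. If $K_X^2<6\chi(\OO_X)$, then $p>0$ and there is a saturated invertible subsheaf $\Theta\subset T_X$ with $\Theta\cdot H>0$. This foliation is $p$-closed.
\end{Theorem}

\begin{proof}
Every rational curve on $X$ is $\pi$-exceptional, and $\pi$ is minimal. Hence $K_X$ is nef and $X$ is not uniruled. We take all degrees with respect to the nef divisor $\pi^*H$.

Suppose that every torsion-free rank one quotient of $\Omega_X$ has non-negative degree. We claim that \eqref{semipos} holds. There are three possibilities.

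If $\Omega_X$ is unstable, then it is an extension of rank one sheaves of non-negative degree. Its tensor powers are then filtered by such sheaves outside a finite set, and the claim follows.

If $\Omega_X$ is semistable, and strongly semistable in case $p>0$, then its tensor powers are semistable; see \cite[Section 6]{lan} for $p>0$. They have non-negative slope, and the claim follows.

Otherwise, let $e\geq1$ be minimal such that $F^{e*}\Omega_X$ is unstable. Let $M$ be the destabilizing subsheaf and $Q$ the quotient. By minimality of $e$, the Cartier connection does not preserve $M$, and so it induces a non-zero map $M\to Q\otimes\Omega_X$. Since $\Omega_X$ is semistable, we get
$$\deg M-\deg Q\,\leq\,\tfrac12\deg K_X,\qquad \deg M+\deg Q\,=\,p^e\deg K_X .$$
Thus $\deg Q\geq0$, and the first argument applies after pulling back by $F^e$.

This proves the claim. Proposition \ref{prop:main} then gives $0\leq c_1^2-c_2=2(K_X^2-6\chi)$, contrary to our assumption.

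So $\Omega_X$ has a rank one quotient of negative degree, and we let $\Theta$ be its dual. In characteristic zero this is impossible, because the cotangent bundle of a non-uniruled variety is generically semipositive \cite{miy}. Finally, the $p$-th power map $F^*\Theta\to T_X/\Theta$ vanishes, since its source has positive degree and its target has negative degree.
\end{proof}

\subsection*{Second case: arbitrary dimension}

\begin{Theorem}
\label{thm:higher}
Let $X$ be a smooth projective $n$-fold, $n\geq2$, that is primitive for a large covering. Then
$$(c_1^2-c_2)\cdot H_1\cdots H_{n-2}\,\geq\,0$$
in each of the following cases:
\begin{enumerate}
\item $H_1,\dots,H_{n-1}$ are very ample, and $\Omega_X$ is nef on a smooth complete intersection curve $H_1\cap\dots\cap H_{n-1}$;
\item $p=0$ and $H_1,\dots,H_{n-2}$ are nef.
\end{enumerate}
\end{Theorem}

\begin{proof}
In case (1) we extend $k$ to an uncountable field. Then $\Omega_X$ is nef on a very general curve of the given type, and so are its symmetric powers. On a very general $T$ these curves are Zariski dense. This gives \eqref{semipos} for $H=H_{n-1}$, and Proposition \ref{prop:main} applies.

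In case (2) we may assume that the $H_i$ are ample, and we choose an ample $H_{n-1}$. Since $X$ is not uniruled, Miyaoka's theorem \cite{miy} says that $\Omega_X$ is nef on a general complete intersection of sufficiently high multiples of the $H_i$. Hence we are in case (1).
\end{proof}

\section{Applications}
\label{sec:applications}

In this section we verify primitivity in three situations.

\subsection*{Abelian varieties and non-positive curvature}

\begin{Theorem}
\label{thm:targets}
Let $V$ be an abelian variety over $k$, or a complex quasi-projective manifold with a complete K\"ahler metric of non-positive sectional curvature. Let $X$ be a smooth projective variety of dimension $n\geq2$, and let $\alpha:X\to V$ be a morphism that is birational onto its image.
\begin{enumerate}
\item If $X$ is a minimal surface of general type, then $K_X^2\geq6\chi(\OO_X)$.
\item If $\alpha$ is finite, then $(c_1^2-c_2)\cdot H_1\cdots H_{n-2}\geq0$ for all nef $H_i$.
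\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\nu:S\to V$ be the normalization of the image. Then $X\to S$ is the minimal resolution in case (1) and an isomorphism in case (2).

First, let $V$ be an abelian variety. Fix a prime $\ell\neq p$, and let $G$ be the image of $\pi_1^{\text{\'et}}(S)$ in the Tate module $T_\ell V$. A non-constant map from a curve to $V$ is non-zero on the Tate module of its Jacobian. Hence the covering is large.

If $(\Gamma,f,g)$ were a $G$-trivial correspondence, then $\nu f-\nu g$ would induce the zero map $\pi_1^{\text{\'et}}(\Gamma)\to T_\ell V$. So it would be constant, and in fact zero because it vanishes on $F$. As $\nu$ is birational onto its image, this would give $f=g$. Thus, $S$ is primitive.

Finally, $\Omega_X$ is generically generated by global sections. So it has no rank one quotient of negative degree, and it is nef on general complete intersection curves. Theorems \ref{thm:surface} and \ref{thm:higher} give the result, where for (2) we approximate nef classes by ample ones.

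Next, let $V$ be non-positively curved, and let $G$ be the image of $\pi_1(S)$ in $\pi_1(V)$. The distance function on $\wt V\times\wt V$ is convex, and hence plurisubharmonic. In particular, $\wt V$ contains no compact curve, and so the covering is large.

A $G$-trivial correspondence gives two equivariant holomorphic maps $f^*\wt S\to\wt V$ that agree over $F$. Their distance descends to a plurisubharmonic function on $\Gamma$, which is constant and thus zero. As before, $f=g$ follows. So $S$ is primitive, and the same two theorems apply.
\end{proof}

\subsection*{Aspherical manifolds}

Here, the canonical map of the universal cover takes the place of $\alpha$. The study of this map by means of $L^2$-forms goes back to Gromov; see \cite{kol}.

\begin{Proposition}
\label{prop:aspherical}
Let $X$ be an aspherical smooth complex projective $n$-fold, and let $\cH$ be the space of holomorphic $L^2$-forms of degree $n$ on its universal cover $\wt X$. If $\cH\neq0$, then the map $\Phi$ defined by $\cH$ is generically injective, and $X$ is primitive.
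\end{Proposition}

\begin{proof}
The group $G=\pi_1(X)$ is torsion-free. Since $\wt X$ is contractible and K\"ahler, it contains no compact curve.

The base ideal of $\cH$ is $G$-invariant, and so it descends to $X$. Let $X'\to X$ be a resolution of this ideal. Then $\cH$ generates a line bundle on the induced covering $\wt X'$ that comes from $X'$, and we obtain an equivariant holomorphic map $\Phi:\wt X'\to\PP(\cH)$. The norms of the evaluation functionals are $G$-invariant, and hence bounded away from zero. On the other hand, each section tends to zero at infinity. So the normalized functionals tend weakly to zero, which shows that $\Phi$ is proper.

Therefore, the analytic space
$$R\,=\,\{(x,y)\mid\Phi(x)=\Phi(y)\}/G$$
is compact. An element of $G$ that preserves a fiber of $\Phi$ has finite order, and so is trivial. Hence $R$ maps injectively onto an algebraic equivalence relation on $X'$. All compact curves in $\wt X'$ are contracted in $\wt X$, and so a general class is finite, say of cardinality $m$.

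We obtain a dense open set $U\subseteq X'$ with a finite \'etale quotient $U\to U_0$ of degree $m$. Moreover, $R$ is a descent datum for the $G$-torsor over $U$. Let $Z$ be a smooth projective compactification of $U_0$, and let $X''\to X'$ resolve the rational map to $Z$. The descended torsor has finite local monodromy along the boundary of $Z$, because its pull-back extends over $X''$. As $G$ is torsion-free, it extends over $Z$.

Since $X$ is a classifying space for $G$, we get a continuous map $Z\to X$ such that $X''\to Z\to X$ is homotopic to the birational morphism $X''\to X$. Comparing degrees, we find $m=1$.

Now let $(\Gamma,f,g)$ be a $G$-trivial correspondence, and replace $\Gamma$ by a resolution. We obtain two equivariant maps $\wt f,\wt g:f^*\wt X\to\wt X$. They are equivariantly homotopic because $\wt X$ is contractible. Let $\eta\in\cH$. By the mean value inequality, the suprema of $|\eta|$ over the translates of a compact set are square-summable. So the homotopy formula gives
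$$\theta\,:=\,\wt f^*\eta-\wt g^*\eta\,=\,d\beta$$
with $\theta$ and $\beta$ in $L^2$. Stokes' theorem on complete manifolds yields $\int\theta\wedge\ov\theta=0$, and thus $\theta=0$. It follows that $\Phi\circ\wt f=\Phi\circ\wt g$. Hence $f=g$, a contradiction.
\end{proof}

\begin{Theorem}
An aspherical smooth complex projective threefold satisfies $K_X^3\geq24\chi(\omega_X)$.
\end{Theorem}

\begin{proof}
The universal cover is large, since it contains no compact curve. In particular, $X$ has no rational curves and $K_X$ is nef. We may therefore assume $\chi(\omega_X)>0$.

By a theorem of Gromov \cite{gro}, a K\"ahler group with non-zero first $L^2$-Betti number is commensurable with a surface group. This is impossible for $\pi_1(X)$, which is torsion-free of cohomological dimension six. So Atiyah's $L^2$-index theorem \cite{ati} gives
$$\chi(\omega_X)\,=\,h^{3,0}_{(2)}-h^{2,0}_{(2)},$$
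and thus $\cH\neq0$. By Proposition \ref{prop:aspherical} and Theorem \ref{thm:higher}, we obtain $K_X^3\geq K_X\cdot c_2=24\chi(\omega_X)$.
\end{proof}

\section{Examples}
\label{sec:examples}

The following examples show that the inequality is sharp and that both exceptions in Theorem \ref{thm:surface} are needed.

\begin{Example}
Let $X$ be a smooth ample divisor in an abelian variety of dimension at least three. It is primitive by the proof of Theorem \ref{thm:targets}. The conormal sequence gives $c(\Omega_X)=(1-K_X)^{-1}$, and so $c_1^2=c_2$. Thus, equality occurs in every dimension and every characteristic. Blowing up a point on such a surface shows that the resolution in Theorem \ref{thm:surface} has to be minimal.
\end{Example}

\begin{Example}
Let $\mathcal L$ be very ample on an abelian surface $V$, and let $m\geq2$ be prime to the characteristic. Let $X\to V$ be the cyclic cover branched over a smooth member of $|\mathcal L^m|$. Then
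\begin{equation}
\label{cyclic}
K_X^2=m(m-1)^2\,(\mathcal L\cdot\mathcal L),\qquad
\chi(\OO_X)=\frac{m(m-1)(2m-1)}{12}\,(\mathcal L\cdot\mathcal L).
\end{equation}
Hence $K_X^2/\chi=12(m-1)/(2m-1)<6$. Since $\Omega_X$ is generically generated, there is no foliation of positive degree. The deck transformations are $G$-trivial correspondences.
\end{Example}

\begin{Example}
In characteristic $p>0$, let $S\to V$ be the $\alpha_{\mathcal L}$-torsor defined by a general section of $\mathcal L^p$. By \cite[Section 2]{lie}, its singularities are of type $A_{p-1}$. So its minimal resolution has the invariants \eqref{cyclic} with $m=p$, and again $K_X^2<6\chi$. This time $S$ is primitive: the argument of Theorem \ref{thm:targets} applies because $S\to V$ is injective on points. The foliation is the relative tangent sheaf, whose degree is that of $\mathcal L$.
\end{Example}

\appendix

\section{The diagonal of a minimal resolution}
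\label{sec:appendix}

It remains to prove the local inequality used in Step 4. It does not involve coverings.

\begin{Proposition}
\label{prop:local}
Let $\pi:X\to S$ be the minimal resolution of a normal surface over $k$, and let $M$ be a line bundle with $R^1\pi_*M=0$. Let $I$ be the ideal of the diagonal in $X\times X$. For $d\geq1$ put $\cG=I^d\otimes(M\boxtimes M)$. Then
$$\len R^2(\pi\times\pi)_*\cG\ \leq\ \len R^1(\pi\times\pi)_*\cG\ <\ \infty .$$
\end{Proposition}

\begin{proof}
By the K\"unneth formula, both sheaves are supported at the points $(o,o)$ with $o$ singular. We fix one such point and denote the two stalks by $R^1$ and $R^2$.

\smallskip
\emph{Characteristic zero.}
We may assume $k=\CC$, and we replace $X$ by a strictly pseudoconvex neighborhood of the exceptional curve $C$. We use two results.
\begin{itemize}
\item[-] A minimal strictly pseudoconvex surface has arbitrarily small deformations that contain no compact curves (Bogomolov and de Oliveira \cite{bdo}).
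\item[-] In a deformation of a strictly pseudoconvex surface, the compact curves can be contracted simultaneously by a proper map, after shrinking (Riemenschneider \cite{rie}).
\end{itemize}
Hence the members with a compact curve lie over a proper analytic subset of the base. Restricting to a suitable disk $D$ with coordinate $t$, we get a smooth family $\mathcal X\to D$ with central fiber $X$. We also get a proper map $\mathcal X\to\mathcal S$ over $D$ that contracts $C$ and nothing else.

Near $C$ we have $H^2(\OO_{\mathcal X})=0$, and so $H^1(\OO_{\mathcal X})\to H^1(\OO_X)$ is surjective. By the exponential sequence, $M$ extends to $\mathcal X$. Using the relative diagonal, we then extend $\cG$ to a sheaf on $\mathcal X\times_D\mathcal X$ that is flat over $D$.

Let $\cR^q$ be its direct images on $\mathcal S\times_D\mathcal S$. The only fiber of dimension at least two is $C\times C$. So $\cR^3=0$, and $\cR^2$ has finite length. The long exact sequence for multiplication by $t$ gives
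$$R^2\,\cong\,\cR^2/t\cR^2\qquad\text{and}\qquad R^1\,\twoheadrightarrow\,\ker\bigl(t:\cR^2\to\cR^2\bigr).$$
The kernel and the cokernel of $t$ on $\cR^2$ have the same length, and the assertion follows.

\smallskip
\emph{A formula on a finite neighborhood.}
Let $C_i$ be the exceptional curves, and choose an effective divisor $Z=\sum z_iC_i$ with $Z\cdot C_i<0$ for all $i$. We regard $\cP=(M\boxtimes M)/\cG$ as a vector bundle on $X$ via the second projection. On the formal completion $\widehat X$ along $Z$ we have
$$R^2=H^1(\cP),\qquad R^1=\operatorname{coker}\bigl(H^0(M)\,\widehat\otimes\,H^0(M)\to H^0(\cP)\bigr).$$
For $r\gg0$, the groups $H^1(\cP(-rZ))$ and $H^1(M(-rZ))$ vanish. Moreover, $H^0(\cP(-rZ))$ maps to zero in $R^1$, which has finite length. Thus, for $r\gg0$,
\begin{equation}
\label{finitelevel}
\len R^1-\len R^2\,=\,\chi(\cP|_{rZ})-\operatorname{rank}\varphi_r,
\end{equation}
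where
$$\varphi_r\,:\,H^0(M|_{(r+d)Z})\otimes H^0(M|_{rZ})\,\to\,H^0(\cP|_{rZ})$$
is the natural map. Note that $\cP|_{rZ}$ and $\varphi_r$ are defined intrinsically on the scheme $(r+d)Z\times rZ$.

\smallskip
\emph{Positive characteristic.}
We lift $\widehat X$, $M$ and the $C_i$ over the Witt ring $W(k)$. There is no obstruction for $\widehat X$ or $M$, because coherent sheaves on $\widehat X$ have no $H^2$. At each step, the obstructions for the curves lie in $\bigoplus H^1(\OO_{C_i}(C_i))$. The map
$$T_{\widehat X}\,\to\,\bigoplus_i\OO_{C_i}(C_i)$$
has a cokernel with finite support, and so it is surjective on $H^1$. Hence these obstructions can be removed by changing the lift of $\widehat X$.

By Grothendieck's existence theorem, the lifts of the schemes $rZ$ are flat and projective over $W(k)$. Their geometric generic fibers form a smooth formal surface in characteristic zero. Its curves have the same intersection numbers and canonical degrees as the $C_i$. By Artin's contraction and algebraization theorems \cite{art1}, \cite{art2}, this formal surface is the completion of a resolution of a normal surface singularity. The resolution is minimal, since $K\cdot C_i\geq0$. By semicontinuity, $H^1(M)=0$ holds there as well.

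Choose $r$ such that \eqref{finitelevel} holds on both fibers. The Euler characteristic is the same on both. Sections of $M$ on multiples of $Z$ lift, because the corresponding $H^1$ vanish. So the rank of $\varphi_r$ on the special fiber is at most its rank on the generic fiber. Hence \eqref{finitelevel} is at least as large on the special fiber as on the generic fiber, where it is non-negative by the first part.
\end{proof}

\end{document}
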